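\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\n}{\nabla}
\newcommand{\w}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\HH}{\mathcal{H}}

\title[Harmonic functions on K\"ahler Ricci shrinkers]{Liouville theorem and dimension estimate for harmonic functions on gradient K\"ahler Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that positive harmonic functions on a complete gradient K\"ahler Ricci shrinker are constant, and that harmonic functions with polynomial growth of a given order form a finite dimensional space. No curvature assumption is made. When the volume grows like $r^{2k}$, the dimension for growth order $d\geq1$ is at most $Cd^{2k-1}(1+\log d)^k$, which is optimal up to the logarithm. As another application of the method, we obtain a uniform Sobolev--Poincar\'e inequality along every compact K\"ahler Ricci flow up to a finite singular time, even if the volume collapses.
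\end{abstract}

\maketitle

\section{Introduction}

Fix a point $p$ of a complete Riemannian manifold. Let $r(x)$ be the distance to $p$, let $B_r$ be the ball of radius $r$ about $p$, and let $V(r)$ be its volume. We write $\HH_d$ for the space of real harmonic functions which obey a bound
\[
|u(x)|\leq C(1+r(x))^d .
\]
If the Ricci curvature is nonnegative, positive harmonic functions are constant by a theorem of Yau \cite{Yau}. Under the same assumption Colding and Minicozzi \cite{CM1} proved that $\dim\HH_d<\infty$, and the optimal power of $d$ was found in \cite{CM2} and \cite{Li}.

We study these two questions on a gradient Ricci shrinker, that is, a complete connected manifold $(M,g)$ with a function $f$ such that
\begin{equation}\label{soliton}
Ric+\n\n f=g .
\end{equation}
Shrinkers model finite time singularities of the Ricci flow. Equation \eqref{soliton} gives good control of the drifted Laplacian $\Delta-\n_{\n f}$, but it says little about $\Delta$ itself. The Ricci curvature may change sign, so the usual gradient estimate and Poincar\'e inequality are not available on large balls.

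To our knowledge, both questions have been answered only under extra hypotheses, even for K\"ahler shrinkers. Munteanu and Sesum \cite{MS} showed that a harmonic function with finite energy on a K\"ahler shrinker is constant; see \cite{Zhao} for recent results under other integrability conditions. J.-Y. Wu and P. Wu \cite{WW} proved $\dim\HH_d<\infty$ when the scalar curvature decays quadratically. Mai and Ou \cite{MO} proved this, and the Liouville theorem for bounded harmonic functions, when the scalar curvature is constant. Holomorphic functions and sections with polynomial growth are better understood, by the work of Munteanu and Wang \cite{MW} and of He and Ou \cite{HO1}, \cite{HO2}.

We answer both questions for all K\"ahler shrinkers. Throughout, $m$ is the complex dimension.

\begin{thm}\label{thm: Liouville}
Let $(M,g,f)$ be a complete noncompact gradient K\"ahler Ricci shrinker. There are constants $C,\Lambda$ such that, for $r\geq1$, every positive harmonic function $u$ on $B_{\Lambda r}$ satisfies
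\[
\sup_{B_r}u\leq C\inf_{B_r}u .
\]
Consequently every positive harmonic function on $M$ is constant, and $\HH_d$ consists of constants when $d>0$ is small enough.
\end{thm}

There is an integer $k$ with $1\leq k\leq m$ such that $V(r)$ is comparable to $r^{2k}$ for $r\geq1$. We recover this fact along the way, and $k$ governs the dimension estimate.

\begin{thm}\label{thm: dimension}
Let $(M,g,f)$ be a complete noncompact gradient K\"ahler Ricci shrinker. Then for all $d\geq1$,
\[
\dim\HH_d\leq C\,d^{2k-1}(1+\log d)^k .
\]
\end{thm}

\begin{remark}
The product of $\mathbb C^k$ with a compact shrinker has $\dim\HH_d\geq c\,d^{2k-1}$, so the power of $d$ cannot be lowered. We do not know whether the logarithm can be removed.
\end{remark}

Theorem \ref{thm: Liouville} is derived from the following scale invariant inequalities.

\begin{thm}\label{thm: SP}
Let $(M,g,f)$ be a complete noncompact gradient K\"ahler Ricci shrinker. Let $\nu>2m$ and $\kappa=\nu/(\nu-2)$. There are constants $C,\Lambda$ such that for all $r\geq1$ we have $C^{-1}r^{2k}\leq V(r)\leq Cr^{2k}$ and
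\begin{align}
\Big(\fint_{B_r}|u|^{2\kappa}\Big)^{1/\kappa}&\leq C\fint_{B_r}\big(r^2|\n u|^2+u^2\big), && u\in Lip_c(B_r),\label{S}\\
\int_{B_r}\Big|u-\fint_{B_r}u\Big|^2&\leq Cr^2\int_{B_{\Lambda r}}|\n u|^2, && u\in Lip(B_{\Lambda r}).\label{P}
\end{align}
\end{thm}

The same proof applies to finite time singularities on compact manifolds.

\begin{thm}\label{thm: compact}
Let $\partial_t\w=-Ric(\w)$ be a K\"ahler Ricci flow on a compact connected K\"ahler manifold $M$, with maximal existence time $T<\infty$. Let $\nu>2m$ and $\kappa=\nu/(\nu-2)$. There is a constant $C$ such that, for every metric $\w(t)$ with $0\leq t<T$ and every smooth $u$,
\[
\Big(\fint_M\Big|u-\fint_Mu\Big|^{2\kappa}\Big)^{1/\kappa}\leq C\fint_M|\n u|^2 .
\]
In particular the first nonzero eigenvalue of $\w(t)$ stays bounded away from zero.
\end{thm}

\begin{remark}\label{rem: GPSS}
When the volume does not tend to zero, such inequalities come from the work of Guo, Phong, Song and Sturm \cite{GPSS1}, \cite{GPSS2}; see also \cite{GT} and \cite{ZZ}. That theory requires an entropy bound for the normalized volume form relative to a fixed volume form. The bound can fail in the collapsing case. For example, it fails on the product of a torus, or of $\mathbb C$, with a compact shrinker which is not Einstein, because the volume forms concentrate on a null set. Diameter bounds that include the collapsing case were proved by Jian and Song \cite{JS2}.
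\end{remark}

Like He and Ou \cite{HO2}, we use the biholomorphisms generated by $\n f$ to pass between large regions and one fixed region. They exploit the fact that holomorphic objects are unaffected by the resulting Ricci flow. Harmonic functions do not have this property, so we work with plurisubharmonic functions instead. Although the metrics degenerate on the fixed region, we show that their plurisubharmonic functions can be very negative only on sets of small normalized volume (Proposition \ref{prop: sublevel}). Plurisubharmonic envelopes then turn this into estimates for the Laplacian.

Controlling the Laplacian through the complex Monge--Amp\`ere operator is the idea of \cite{GPSS1}, and Proposition \ref{prop: sublevel} replaces the entropy bound used there. Its proof adapts an argument of Dinh, Nguyen and Sibony \cite{DNS}, with the flow serving as a regularization. Envelopes were used for estimates of Alexandrov--Bakelman--Pucci type by Y. Wang \cite{Wang}, and our iteration over level sets is modeled on Ko\l odziej's \cite{Kol}. The final dimension count follows Li \cite{Li}, as does the one in \cite{HO2}.

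\begin{remark}
We rely on three recent preprints, whose results are stated in Theorem \ref{thm: cited}. Our constants may depend on the shrinker and on $p$, or on the given compact flow, and on $\nu$. They never depend on $r$, $d$, $t$ or $u$. We claim \eqref{S} and \eqref{P} only for balls centered at the fixed point $p$.
\end{remark}

Section \ref{sec: flow} sets up the flow. Section \ref{sec: psh} contains the estimates for plurisubharmonic functions. Theorems \ref{thm: SP} and \ref{thm: compact} are proved in Section \ref{sec: SP}, and Theorems \ref{thm: Liouville} and \ref{thm: dimension} in Section \ref{sec: harmonic}.

\section{The associated K\"ahler Ricci flow}\label{sec: flow}

\subsection{Definitions and basic properties}
Put $dd^c=\sqrt{-1}\partial\bar\partial$, and abbreviate plurisubharmonic to psh. Let $\w$ be a K\"ahler form with Ricci form $\rho(\w)$, Riemannian Laplacian $\Delta$ and Riemannian scalar curvature $S$. Then $\tr_\w dd^cu=\frac12\Delta u$ and $\tr_\w\rho(\w)=\frac12S$. On a K\"ahler shrinker $\n f$ is real holomorphic, and after adding a constant to $f$ we have
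\begin{equation}\label{identities}
\rho(\w)+dd^cf=\w,\qquad S+\Delta f=2m,\qquad S+|\n f|^2=2f .
\end{equation}
Moreover $S\geq0$ by \cite{Chen}, and $|\sqrt{2f}-r(x)|$ is bounded by \cite{CZ}. We also need the following results.

\begin{thm}\label{thm: cited}
\begin{enumerate}
\item[(a)] (Li--Zhang \cite[Theorem 1.1]{LZ2}.) Every complete gradient K\"ahler Ricci shrinker has bounded scalar curvature.
\item[(b)] (Sun--Zhang \cite{SZ}.) Every complete gradient K\"ahler Ricci shrinker admits a projective morphism onto an affine variety. In particular it admits a proper holomorphic map to some $\mathbb C^N$.
\item[(c)] (Jian--Song \cite{JS1}.) A K\"ahler Ricci flow on a compact K\"ahler manifold with maximal existence time $T<\infty$ satisfies $S\leq C/(T-t)$.
\end{enumerate}
\end{thm}

We treat two situations together.

\textbf{Case A.} $M$ is a noncompact K\"ahler shrinker. For $\tau>0$ let $\Phi_\tau$ be the flow of $\n f$ at time $-\frac12\log\tau$, so that $\Phi_{\sigma\tau}=\Phi_\sigma\circ\Phi_\tau$. Set
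\[
\w_\tau=\tau\Phi_\tau^*\w,\qquad F_\tau=\tau f\circ\Phi_\tau .
\]

\textbf{Case B.} $\w(t)$ is a flow as in Theorem \ref{thm: compact}, rescaled so that $T=1$. Set $\w_\tau=\w(1-\tau)$, $\w=\w(0)$ and $F_\tau=0$.

In both cases $\w_1=\w$, and there is a constant $A\geq1$ such that
\begin{equation}\label{flow}
\partial_\tau\w_\tau=\rho(\w_\tau),\qquad -A\leq\tfrac12S_\tau\leq A/\tau\qquad(0<\tau\leq1).
\end{equation}
The upper bound is Theorem \ref{thm: cited}. In Case B the lower bound follows from the maximum principle. Until Section \ref{sec: harmonic}, gradients and Laplacians refer to $\w_\tau$ unless stated otherwise, and constants are independent of $\tau\in(0,1]$.

In Case A we have $\tau S_\tau=S\circ\Phi_\tau\in[0,2A]$, and \eqref{identities} gives
\begin{equation}\label{Ftau}
\partial_\tau F_\tau=\tfrac12\tau S_\tau,\qquad \Delta F_\tau=2m-\tau S_\tau,\qquad|\n F_\tau|^2\leq2F_\tau .
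\end{equation}
Hence $F_\tau$ converges uniformly, as $\tau\to0$, to a continuous function $F\geq0$ with
\begin{equation}\label{F}
F\leq F_\tau\leq F+A\tau,\qquad F\circ\Phi_\sigma=F/\sigma .
\end{equation}
In Case B let $F=0$. For $a>0$ define
\[
D_a=\{F<a\}.
\]
In Case B this is all of $M$. In Case A it is relatively compact, since $F\geq f-A$. It is also nonempty and connected, because $\Phi_\sigma$ preserves $D_a$ for $\sigma\geq1$ and maps any given compact set into $D_a$ for large $\sigma$.

Let $\ell_\tau=\log(\w_\tau^m/\w^m)$. Then $\partial_\tau\ell_\tau=\frac12S_\tau$, so
\begin{equation}\label{ell}
-A\leq\ell_\sigma-\ell_\tau\leq A\log(\sigma/\tau)\qquad(\tau\leq\sigma\leq1).
\end{equation}
Since $\rho(\w_\tau)=\rho(\w)-dd^c\ell_\tau$, integrating \eqref{flow} gives
\begin{equation}\label{potential}
\w_\tau=\w-(1-\tau)\rho(\w)+dd^c\int_\tau^1\ell_s\,ds .
\end{equation}
By \eqref{ell}, the last integral is uniformly bounded and converges uniformly as $\tau\to0$. Thus $\w_\tau$ converges to a closed positive current $\alpha$ with continuous local potentials. With $\phi_\tau=\tau\int_0^1\ell_s\,ds-\int_0^\tau\ell_s\,ds$ we have
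\begin{equation}\label{theta}
\w_\tau=\vt_\tau+dd^c\phi_\tau,\qquad\vt_\tau:=(1-\tau)\alpha+\tau\w,\qquad|\phi_\tau|\leq C\sqrt\tau .
\end{equation}
In Case A, \eqref{identities} gives $\w_\tau=\tau\rho(\w)+dd^c(F_\tau-\tau\ell_\tau)$, so $\alpha=dd^cF$. In both cases, therefore,
\begin{equation}\label{Fpsh}
0\leq dd^cF\leq\alpha .
\end{equation}

Let $k\in\{0,\dots,m\}$ be the largest integer for which the Bedford--Taylor product $\alpha^k$ is nonzero. Define
\[
\mu_\tau=\tau^{k-m}\w_\tau^m .
\]
The measure $\alpha^k\wedge\w^{m-k}$ has positive mass on every $D_a$, since in Case A the support of $\alpha^k$ is invariant under $\Phi_\sigma$. In Case A we also have $k\geq1$. Otherwise $F$ would be a proper nonnegative pluriharmonic function on a noncompact manifold, contradicting the minimum principle.

\subsection{Holomorphic functions and cut-off functions}
We need cut-off functions with small complex Hessian. For a real $(1,1)$-form $\beta$, let $|\beta|$ be the largest absolute value of its eigenvalues relative to $\w_\tau$. The first half of the next proof is a standard Schwarz type estimate; compare \cite{LZ1}.

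\begin{lem}\label{lem: cutoff}
For each $L\geq1$ there is a smooth compactly supported function $h:M\to[-L,0]$, equal to $-L$ on $D_2$, such that for all $\tau\in(0,1]$
\[
|\n h|\leq C_L,\qquad|dd^ch|\leq\tfrac12|h/L|^{1/2}.
\]
\end{lem}

\begin{proof}
In Case B take $h=-L$. In Case A let $z:M\to\mathbb C^N$ be proper and holomorphic, and let $u$ be the real or imaginary part of a component of $z$. Put $\Box=-\partial_\tau-\frac12\Delta$. Since $u$ is harmonic for every $\w_\tau$, the Bochner formula and \eqref{Ftau} give
\[
\Box u^2=-|\n u|^2,\qquad\Box|\n u|^2=-|\n\n u|^2,\qquad\Box F_\tau=-m .
\]
Fix $a$. Let $\eta$ be a fixed smooth function of $F_\tau$, equal to $1$ where $F_\tau\leq a+A$ and to $0$ where $F_\tau\geq a+A+1$. Then $|\n\eta|$ and $|\Box\eta|$ are bounded, so
\[
\Box(\eta^2|\n u|^2)\leq-\eta^2|\n\n u|^2+C|\n u||\n\n u||\eta|+C|\n u|^2\leq C_1|\n u|^2 .
\]
Apply the maximum principle to $\eta^2|\n u|^2+C_1u^2$ on $\{F\leq a+A+1\}$, starting from $\tau=1$. It shows that $|\n u|$ is bounded on $D_a$, uniformly in $\tau$.

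Now choose $\chi\in C_c^\infty(\mathbb C^N)$ with $0\leq\chi\leq1$ and $\chi=1$ on $z(D_2)$. The function $\chi\circ z$ has compact support. Its gradient and its complex Hessian $z^*dd^c\chi$ are uniformly bounded. Hence $h_0=-(\chi\circ z)^4$ satisfies $|\n h_0|\leq C_0$ and $|dd^ch_0|\leq C_0|h_0|^{1/2}$ for all $\tau\in(0,1]$, with some $C_0\geq1$. Let $R=2C_0L$ and $h=L\,h_0\circ\Phi_R$. The conclusions follow from $\Phi_R^*\w_{\tau/R}=\w_\tau/R$ and $\Phi_R(D_2)\subset D_2$.
\end{proof}

\section{Plurisubharmonic functions along the flow}\label{sec: psh}

\subsection{General discussion}
Let $\vt$ be a closed positive $(1,1)$-current with continuous local potentials. A function $w$ is $\vt$-psh if its sum with each local potential is psh. We use the following standard facts about bounded $\vt$-psh functions on a domain $D$; see \cite{BT} and \cite{GZ}.

\begin{enumerate}
\item[(P1)] The mass of $\bigwedge_{i=1}^m(\vt+dd^cw_i)$ on $D$ is unchanged if the $w_i$ are changed on a compact subset. If $T$ is a product of $m-1$ such currents, then $\int\theta\,dd^c\phi\wedge T=\int\phi\,dd^c\theta\wedge T$ whenever $\theta,\phi$ are locally differences of bounded psh functions and $\theta$ has compact support.
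\item[(P2)] If $\{v<w\}\Subset D$, then $\int_{\{v<w\}}(\vt+dd^cw)^m\leq\int_{\{v<w\}}(\vt+dd^cv)^m$.
\item[(P3)] If $v\leq w$, then $(\vt+dd^cv)^m\leq(\vt+dd^cw)^m$ on the set $\{v=w\}$.
\item[(P4)] If $\vt$ is a K\"ahler form, $\psi$ is bounded and continuous, and $v$ is the largest $\vt$-psh function below $\psi$, then $(\vt+dd^cv)^m=0$ on $\{v<\psi\}$.
\end{enumerate}
We also use uniform exponential integrability (\cite[Theorem 4.4.5]{Hor}, \cite{Tian}).
\begin{enumerate}
\item[(P5)] Given a connected open set $D$, a compact set $K\subset D$ and $C_0>0$, there are $C,\gamma_0>0$ such that $\int_Ke^{-\gamma_0w}\w^m\leq C$ for every $C_0\w$-psh function $w$ on $D$ with $w\leq C_0$ and $\sup_Kw\geq-C_0$.
\end{enumerate}

\begin{lem}\label{lem: mass}
Let $0<a<a'$ and $K\geq1$. If $w_1,\dots,w_m$ are $(\alpha+\tau\w)$-psh on $D_{a'}$ and $|w_i|\leq K$, then
\begin{equation}\label{mass}
\int_{D_a}\bigwedge_{i=1}^m(\alpha+\tau\w+dd^cw_i)\leq CK^m\tau^{m-k}.
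\end{equation}
Moreover $C^{-1}\leq\mu_\tau(D_a)\leq C$. Here $C$ depends on $a$ and $a'$.
\end{lem}

\begin{proof}
Choose $a<a_1<a_2<a'$. Let $B=C_1K(F-a_1)$, where $C_1$ is so large that $B<-K$ on $D_a$ and $B>K$ outside $D_{a_2}$. The function $\max(w_i,B)$ equals $w_i$ on $D_a$ and equals $B$ outside $D_{a_2}$. By (P1) and \eqref{Fpsh}, the left side of \eqref{mass} is at most
\[
\int_{D_{a'}}\big((1+C_1K)\alpha+\tau\w\big)^m .
\]
This proves \eqref{mass}, since $\alpha^j=0$ for $j>k$. Taking $w_i=\phi_\tau$ gives the upper bound for $\mu_\tau(D_a)$.

For the lower bound we may assume that $\tau\leq\frac14$ and $|\phi_\tau|<a/8$, because the remaining values of $\tau$ lie in a compact subinterval of $(0,1]$. The function $w=\max(\phi_\tau,\frac a4-\frac F2)$ is $\vt_\tau$-psh. It equals $\frac a4-\frac F2$ on $D_{a/4}$ and equals $\phi_\tau$ outside $D_{3a/4}$. Hence
\[
\int_{D_a}\w_\tau^m=\int_{D_a}(\vt_\tau+dd^cw)^m\geq\int_{D_{a/4}}\big(\tfrac14\alpha+\tau\w\big)^m\geq c\,\tau^{m-k}.\qedhere
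\]
\end{proof}

\subsection{Estimate of sublevel sets}
The measures $\mu_\tau$ need not be uniformly integrable with respect to $\w^m$, by Remark \ref{rem: GPSS}. The next estimate holds nevertheless, because we test $\mu_\tau$ only against $\w_\tau$-psh functions.

\begin{prop}\label{prop: sublevel}
For $0<a<a'$ there are $C,\gamma>0$ with the following property. If $w\leq0$ is $\w_\tau$-psh on $D_{a'}$ and vanishes at some point of $D_a$, then
\[
\mu_\tau(D_a\cap\{w<-s\})\leq Ce^{-\gamma s}\qquad\text{for all }s\in\mathbb R .
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem: mass} we may assume that $s$ is large. Choose $a<a_1<a_2<a'$. By \eqref{potential}, $w$ differs by a uniformly bounded function from a $C_0\w$-psh function on $D_{a'}$, with $C_0$ independent of $\tau$. Also $\mu_\sigma\leq e^A\sigma^{-m}\w^m$ by \eqref{ell}. So (P5) gives
\begin{equation}\label{crude}
\mu_\sigma(D_{a_2}\cap\{w<-s\})\leq C\sigma^{-m}e^{-\gamma_0s}\qquad\text{for all }\sigma\in(0,1].
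\end{equation}
Fix $\sigma=e^{-\gamma_0s/(2m)}\leq\frac12$. If $\tau\geq\sigma$, then \eqref{crude} applied to $\mu_\tau$ finishes the proof. Suppose that $\tau<\sigma$. We will compare $\mu_\tau$ with $\mu_\sigma$.

Let $B=C_1s(F-a_1)$, with $C_1$ so large that $B\leq-s-1$ on $D_a$. Define
\[
w_1=\max(w,B,-s),\qquad w_2=\max(w,B,-s-1),\qquad\theta=w_1-w_2 .
\]
The $w_i$ are $\w_\tau$-psh on $D_{a'}$, and $|w_i|\leq Cs$. We have $0\leq\theta\leq1$. The function $\theta$ vanishes where $w\geq-s$ or $F\geq a_1$, and it equals $1$ on $D_a\cap\{w\leq-s-1\}$.

For $t\in\{\tau,\sigma\}$, \eqref{theta} and (P1) give
\[
\int\theta\,(\w_t^m-\vt_t^m)=\sum_{j=0}^{m-1}\int_{D_{a_2}}\phi_t\,dd^c\theta\wedge\w_t^j\wedge\vt_t^{m-1-j}.
\]
Write $dd^c\theta=(\w_\tau+dd^cw_1)-(\w_\tau+dd^cw_2)$. Since $\tau\leq t$, each of the positive currents $\w_\tau+dd^cw_i$, $\w_t$ and $\vt_t$ is dominated by a current $\alpha+t\w+dd^cw'$ with $|w'|\leq Cs$. Thus \eqref{mass} and $|\phi_t|\leq C\sqrt\sigma$ imply
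\begin{equation}\label{replace}
t^{k-m}\Big|\int\theta\,(\w_t^m-\vt_t^m)\Big|\leq Cs^m\sqrt\sigma,\qquad t\in\{\tau,\sigma\}.
\end{equation}
On the other hand,
\[
t^{k-m}\vt_t^m=\sum_{j=0}^k\binom mj(1-t)^jt^{k-j}\alpha^j\wedge\w^{m-j}.
\]
As $\tau<\sigma\leq\frac12$, this shows that $\tau^{k-m}\vt_\tau^m\leq2^m\sigma^{k-m}\vt_\sigma^m$. Combining this with \eqref{replace} and \eqref{crude}, we obtain
\begin{align*}
\mu_\tau(D_a\cap\{w\leq-s-1\})&\leq\int\theta\,d\mu_\tau\leq2^m\int\theta\,d\mu_\sigma+Cs^m\sqrt\sigma\\
&\leq Ce^{-\gamma_0s/2}+Cs^me^{-\gamma_0s/(4m)}.\qedhere
\end{align*}
\end{proof}

\subsection{A maximum principle}
The following lemma connects psh functions with the Laplacian.

\begin{lem}\label{lem: envelope}
Let $\psi\leq0$ be a continuous function with compact support in $D_a$, which is $C^2$ on $U=\{\psi<0\}$. There is a bounded $\w_\tau$-psh function $v\leq\psi$ on $D_a$ such that, for every K\"ahler form $\w'$ on $U$,
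\[
\int_{\{v<0\}}\w_\tau^m\leq\int_U\Big(\frac1m\tr_{\w'}(\w_\tau+dd^c\psi)\Big)_+^m\,\w'^m .
\]
\end{lem}

\begin{proof}
Let $v$ be the largest $\w_\tau$-psh function on $D_a$ below $\psi$. For large $C$ the psh function $C(F-a)$ lies below $\psi$, hence below $v$. So $v$ is bounded, and $\{v<-\epsilon\}\Subset D_a$ for each $\epsilon>0$. Apply (P2) with $w=-\epsilon$, let $\epsilon\to0$, and use (P4). This gives
\[
\int_{\{v<0\}}\w_\tau^m\leq\int_\Gamma(\w_\tau+dd^cv)^m,\qquad\Gamma=U\cap\{v=\psi\}.
\]
At each point of $\Gamma$ the function $\psi$ touches $v$ from above, so $\w_\tau+dd^c\psi\geq0$ there. Hence for every $\epsilon>0$ both $v$ and $\psi$ are $(1+\epsilon)\w_\tau$-psh near $\Gamma$. By (P3), on $\Gamma$ we have
\[
(\w_\tau+dd^cv)^m\leq((1+\epsilon)\w_\tau+dd^cv)^m\leq((1+\epsilon)\w_\tau+dd^c\psi)^m .
\]
Let $\epsilon\to0$, and apply the arithmetic-geometric mean inequality to the eigenvalues of $\w_\tau+dd^c\psi$ relative to $\w'$.
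\end{proof}

For $0<y\leq1$ define
\[
\Theta_\tau(y)=y^{1/k}+\tau^{1-k/m}y^{1/m}\quad\text{if }k\geq1,\qquad\Theta_\tau(y)=y^{1/m}\quad\text{if }k=0 .
\]
Note that $\Theta_\tau(y)\leq2y^{1/m}$ and $\Theta_\tau(y/2)\leq2^{-1/m}\Theta_\tau(y)$.

\begin{prop}\label{prop: ABP}
For $a>0$ there are $C>0$ and $y_0\in(0,\frac12)$ with the following property. Let $u\geq0$ be continuous with compact support in $D_a$. Suppose that on $\{u>0\}$ it is $C^2$ and satisfies $\Delta u\geq-\lambda$, where $\lambda>0$ is a constant. If $0<y\leq y_0$ and $\mu_\tau(\{u>0\})\leq y$, then
\[
\sup u\leq C\lambda\,\Theta_\tau(y)\log(1/y).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem: mass}, we can fix $y_0\in(0,\frac12)$ such that $(A+2)^my_0<\mu_\sigma(D_a)$ for all $\sigma\in(0,1]$.

\textbf{Claim:} $\mu_\tau(\{u>t\})\leq y/2$ for $t=C\lambda\,\Theta_\tau(y)\log(1/y)$.

Given the Claim, apply it again to $(u-t)_+$ and $y/2$, and continue. This shows that $u$ exceeds
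\[
C\lambda\sum_{j\geq0}\Theta_\tau(2^{-j}y)\log(2^j/y)\leq C'\lambda\,\Theta_\tau(y)\log(1/y)
\]
only on a null set. The proposition follows by continuity.

\textit{Proof of Claim.} We use the metric at an earlier time $\sigma=q\tau$. Put $q=\min(1/\tau,(y_0/y)^{1/k})$ if $k\geq1$, and $q=1$ if $k=0$. Let $P=(y_0q^{m-k}/y)^{1/m}$. Then
\[
\sigma\leq1,\qquad1\leq q\leq P,\qquad q\leq1/y,\qquad P^{-1}\leq C\Theta_\tau(y).
\]
Let $\zeta=\int_\tau^\sigma(\ell_s-\ell_\tau)\,ds$. By \eqref{flow} and \eqref{ell},
\[
\w_\sigma+dd^c\zeta=\w_\tau+(\sigma-\tau)\rho(\w_\tau),\qquad|\zeta|\leq K:=A(1+\log q).
\]
Consider $\psi=\min(0,\zeta+K-Pu/\lambda)$. The set $U=\{\psi<0\}$ is contained in $\{u>0\}$, and on $U$
\[
\tr_{\w_\tau}(\w_\sigma+dd^c\psi)\leq m+Aq+\tfrac12P\leq m(A+2)P .
\]
Apply Lemma \ref{lem: envelope} on $D_{2a}$ at time $\sigma$, with $\w'=\w_\tau$. We get an $\w_\sigma$-psh function $v\leq\psi$ such that
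\[
\mu_\sigma(\{v<0\})\leq\sigma^{k-m}(A+2)^mP^m\tau^{m-k}y=(A+2)^my_0<\mu_\sigma(D_a).
\]
Therefore $v$ vanishes somewhere in $D_a$, and Proposition \ref{prop: sublevel} applies to $v$ and $\mu_\sigma$. On $\{u>t\}$ we have $v<2K-Pt/\lambda$. Also $\mu_\tau\leq e^Aq^{m}\mu_\sigma$ by \eqref{ell}. Thus
\[
\mu_\tau(\{u>t\})\leq Cq^m\exp\big(2\gamma K-\gamma Pt/\lambda\big).
\]
Since $q\leq1/y$, the right side is at most $y/2$ once $t\geq C\lambda P^{-1}\log(1/y)$.
\end{proof}

\section{Sobolev and Poincar\'e inequalities}\label{sec: SP}

In this section $\nu>2m$ is fixed, $\kappa=\nu/(\nu-2)$, and we write $\mu=\mu_\tau$.

\subsection{The Sobolev inequality}

\begin{prop}\label{prop: Sobolev}
For $a>0$ there is $C$ such that every $u\in Lip_c(D_a)$ satisfies
\begin{align}
\int u^2\,d\mu&\leq C\mu(\{u\neq0\})^{2/\nu}\int(|\n u|^2+u^2)\,d\mu,\label{FK}\\
\Big(\int|u|^{2\kappa}d\mu\Big)^{1/\kappa}&\leq C\int(|\n u|^2+u^2)\,d\mu.\label{Sob}
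\end{align}
\end{prop}

\begin{proof}
Let $y=\mu(\{u\neq0\})$. If $y=0$ or $y>y_0$, then \eqref{FK} is trivial. Otherwise take a smooth domain $\Omega\Subset\{u\neq0\}$, and let $\lambda$ be its first Dirichlet eigenvalue. Normalize the first eigenfunction to have maximum $1$, and extend it by zero. Proposition \ref{prop: ABP} gives
\[
1\leq C\lambda y^{1/m}\log(1/y)\leq C\lambda y^{2/\nu}.
\]
Taking the infimum of $\lambda$ over all such $\Omega$ proves \eqref{FK}.

We deduce \eqref{Sob} by truncation, as in \cite{BCLS}. For $j\in\mathbb Z$ let
\[
u_j=\min((|u|-2^j)_+,2^j),\quad b_j=4^{\kappa j}\mu(\{|u|>2^j\}),\quad E_j=\int(|\n u_j|^2+u_j^2)\,d\mu .
\]
Then $b=\sum b_j$ is finite and comparable to $\int|u|^{2\kappa}d\mu$, and $\sum E_j\leq\int(|\n u|^2+u^2)\,d\mu$. Since $\kappa-1=2\kappa/\nu$, applying \eqref{FK} to $u_j$ gives $b_{j+1}\leq Cb_j^{2/\nu}E_j$. Summing over $j$ yields $b^{1-2/\nu}\leq C\sum E_j$, which is \eqref{Sob}.
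\end{proof}

\subsection{The Poincar\'e inequality}
We first show that two sets of definite measure cannot be separated by a function of small energy. Such a function would produce a psh function which vanishes at a point of one set and is very negative on most of the other.

\begin{lem}\label{lem: separation}
For each $\delta>0$ there are $a>3$ and $E_0>0$ with the following property. If $u:D_a\to[0,1]$ is locally Lipschitz and $\int_{D_a}|\n u|^2d\mu\leq E_0$, then one of the sets $D_2\cap\{u=0\}$ and $D_2\cap\{u=1\}$ has measure at most $\delta$.
\end{lem}

\begin{proof}
Let $C,\gamma$ be the constants of Proposition \ref{prop: sublevel} for $D_2\subset D_3$. Fix $L\geq1$ with $Ce^{-\gamma L/2}\leq\delta/2$, and take $h$ from Lemma \ref{lem: cutoff}. Choose $a>3$ and a smooth domain $\Omega$ with $\operatorname{supp}h\subset\Omega\Subset D_a$. In Case B take $\Omega=M$.

Suppose that no $E_0$ works. Then there is a sequence of pairs $(\tau,u)$ whose energies tend to zero, while both sets have measure greater than $\delta$. We write $o(1)$ for quantities tending to zero along this sequence.

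For each positive integer $n$, one of the sets $\{j/n<u<(j+1)/n\}$, $0\leq j<n$, has measure at most $\mu(D_a)/n$. Replace $u$ by $\min(1,(nu-j)_+)$, and let $n\to\infty$ slowly along the sequence. The energy still tends to zero and the two sets do not shrink. So we may also assume that $\mu(\{0<u<1\})=o(1)$.

The form $\w'=\w_\tau+dd^ch$ is K\"ahler, with $\frac12\w_\tau\leq\w'\leq\frac32\w_\tau$. Write
\[
\mu'=\tau^{k-m}\w'^m=(1+G)\mu,\qquad\text{so that}\quad|G|\leq C|h|^{1/2}.
\]
Let $w$ minimize $\int_\Omega(|\n w|_{\w'}^2+(w-u)^2)\,d\mu'$ over $W^{1,2}(\Omega)$. Then $0\leq w\leq1$, $w$ is $C^2$ in $\Omega$, and $\Delta_{\w'}w=w-u$. Using $u$ as a competitor gives $\int_\Omega(w-u)^2d\mu'=o(1)$. Hence there is $\epsilon=o(1)$ such that the set
\[
Z=\{0<u<1\}\cup\{x\in\Omega:|w-u|>\epsilon\}
\]
has measure $o(1)$.

Define $\psi=\min(0,\,h+2L(1-w))$ on $\Omega$, and extend it by zero. The set $U=\{\psi<0\}$ lies in $\{h<0\}$, and on $U$
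\[
\tr_{\w'}(\w_\tau+dd^c\psi)=m+L(u-w).
\]
By Lemma \ref{lem: envelope} there is an $\w_\tau$-psh function $v\leq\psi$ on $D_a$ with
\begin{equation}\label{vneg}
\mu(\{v<0\})\leq\int_U(1+L|u-w|)^m\,d\mu'=\mu(U)+\int_UG\,d\mu+o(1).
\end{equation}

We show that $\int_UG\,d\mu=o(1)$. By Stokes' theorem and the bound for $|\n h|$,
\[
\int uG\,d\mu=-\tau^{k-m}\sum_{j=0}^{m-1}\int du\wedge d^ch\wedge\w'^j\wedge\w_\tau^{m-1-j}=o(1).
\]
Consider a point of $\Omega\setminus Z$. If $u=0$ there, then $h+2L(1-w)\geq L-2L\epsilon>0$, so the point is not in $U$. If $u=1$ and the point is not in $U$, then $|h|\leq2L\epsilon$. In all cases $|(1_U-u)G|\leq C\sqrt{L\epsilon}$ on $\Omega\setminus Z$. Since $G$ is bounded and supported in $\Omega$, we get $\int_UG\,d\mu=o(1)$.

As $U\subset\{v<0\}$, \eqref{vneg} now gives $\mu(\{v<0\}\setminus U)=o(1)$. The set $(D_2\cap\{u=0\})\setminus Z$ is disjoint from $U$ and has measure at least $\delta-o(1)$. So $v$ vanishes at one of its points. On $(D_2\cap\{u=1\})\setminus Z$ we have
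\[
v\leq\psi\leq-L+2L\epsilon<-L/2 .
\]
By Proposition \ref{prop: sublevel} and the choice of $L$, it follows that $\mu(D_2\cap\{u=1\})\leq\delta/2+o(1)$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop: Poincare}
There are $a>3$ and $C$ such that, for $\tau\leq1/(2A)$ and every locally Lipschitz function $u$ on $D_a$,
\[
\inf_{c\in\mathbb R}\int_{D_1}(u-c)^2d\mu\leq C\int_{D_a}|\n u|^2d\mu .
\]
\end{prop}

\begin{proof}
Let $\delta>0$ be smaller than $\frac12\inf_\tau\mu_\tau(D_1)$. One more smallness condition will be imposed on it below. Take $a$ and $E_0$ from Lemma \ref{lem: separation}.

\textbf{Claim:} If $0\leq u\leq1$ and $\mu(D_1\cap\{u=0\})\geq\frac12\mu(D_1)$, then
\[
\mu(D_1\cap\{u=1\})\leq CE,\qquad E:=\int_{D_a}|\n u|^2d\mu .
\]

\textit{Proof of Claim.} This is trivial if $E>E_0/4$. Otherwise Lemma \ref{lem: separation}, applied to $\min(2u,1)$, gives $\mu(D_2\cap\{u\geq\frac12\})\leq\delta$. For $j\geq0$ set
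\[
s_j=\tfrac32+2^{-j-1},\qquad t_j=1-2^{-j-1},\qquad z_j=\mu(\{F_\tau<s_j\}\cap\{u>t_j\}).
\]
By \eqref{F} and $A\tau\leq\frac12$, we have $z_0\leq\delta$ and $z_j\geq\mu(D_1\cap\{u=1\})$ for all $j$. Let $\eta_j$ be the piecewise linear function of $F_\tau$ which equals $1$ for $F_\tau\leq s_{j+1}$ and $0$ for $F_\tau\geq s_j$. Then $|\n\eta_j|\leq C2^j$. Applying \eqref{FK} on $D_3$ to $\eta_j(u-t_j)_+$ gives
\[
z_{j+1}\leq C_116^jz_j^{2/\nu}(E+z_j),
\]
where $C_1$ does not depend on $\delta$. If $z_j\geq E$ for all $j$, then $z_{j+1}\leq2C_116^jz_j^{1+2/\nu}$. This forces $z_j\to0$, provided $\delta\leq(2C_1)^{-\nu/2}16^{-\nu^2/4}$, which we assume. In any case $\inf_jz_j\leq E$, and the Claim follows.

For general $u$, let $c$ be a median of $u$ on $D_1$, and let $w$ be either $(u-c)_+$ or $(c-u)_+$. The Claim, applied to $\min(1,(2^{-j}w-1)_+)$, gives
\[
4^j\mu(D_1\cap\{w\geq2^{j+1}\})\leq C\int_{D_a\cap\{2^j<w<2^{j+1}\}}|\n u|^2d\mu .
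\]
Summing over $j\in\mathbb Z$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: SP}]
The map $\Phi_\tau$ is an isometry from $(D_a,\w_\tau)$ onto $(D_{a/\tau},\tau\w)$. It carries $\mu_\tau$ to $m!\,\tau^k$ times the Riemannian measure of $g$. Recall that $f-A\leq F\leq f$ and that $|\sqrt{2f}-r(x)|$ is bounded. Hence, with $a$ as in Proposition \ref{prop: Poincare}, there are constants $a_0\geq2A$ and $\Lambda\geq1$ such that for $r\geq1$ and $\tau=1/(a_0r^2)$,
\[
B_r\subset D_{1/\tau}\subset D_{a/\tau}\subset B_{\Lambda r}.
\]
Lemma \ref{lem: mass} gives $V(r)\leq Cr^{2k}$ and $V(\Lambda r)\geq cr^{2k}$ for $r\geq1$. This proves the volume estimate. The inequalities \eqref{S} and \eqref{P} are now \eqref{Sob} and Proposition \ref{prop: Poincare}, transported by $\Phi_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: compact}]
In Case B we have $D_a=M$, and $\mu_\tau$ is uniformly comparable to the normalized volume measure by Lemma \ref{lem: mass}. For $\tau\leq1/(2A)$, apply \eqref{Sob} to $u-\fint_Mu$ and use Proposition \ref{prop: Poincare}. For the remaining $\tau$ the metrics are uniformly equivalent to $\w$, and the inequality is classical.
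\end{proof}

\section{Harmonic functions with polynomial growth}\label{sec: harmonic}

From now on $(M,g,f)$ is a noncompact K\"ahler shrinker, and integrals refer to $g$ unless a measure is displayed.

\subsection{The Liouville theorem}
We follow Moser \cite{Mos}, whose argument uses only concentric balls. We need the lemma of Bombieri and Giusti (\cite{BG}, \cite[Lemma 2.2.6]{SC}) in the following form. Suppose that a positive continuous function $w$ on $\overline{B_r}$ satisfies
\begin{equation}\label{BG1}
\sup_{B_{sr}}w^q\leq\frac{C_1}{(t-s)^{N}V(r)}\int_{B_{tr}}w^q\qquad\big(\tfrac12\leq s<t\leq1,\ 0<q\leq1\big),
\end{equation}
and that for all $\lambda>0$
\begin{equation}\label{BG2}
\Vol(B_r\cap\{\log w>\lambda\})\leq C_1V(r)/\lambda .
\end{equation}
Then $\sup_{B_{r/2}}w$ is bounded by a constant depending only on $C_1$ and $N$.

\begin{proof}[Proof of Theorem \ref{thm: Liouville}]
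Fix $\nu>2m$, and let $\kappa,\Lambda$ be as in Theorem \ref{thm: SP}. Let $r\geq1$, and let $u>0$ be harmonic on $B_{2\Lambda r}$. For a cut-off function $\eta$ and $q\neq1$, testing $\Delta u=0$ against $\eta^2u^{q-1}$ gives
\begin{equation}\label{Cacc}
\int\eta^2u^{q-2}|\n u|^2\leq\frac4{(q-1)^2}\int|\n\eta|^2u^q .
\end{equation}
Suppose that $q<0$, or that $q=\kappa^{i+1/2}$ for some $i\in\mathbb Z$. Then $|q_j/(q_j-1)|$ is bounded along the sequence $q_j=q\kappa^j$, by a constant depending only on $\kappa$. Moser iteration with \eqref{S}, \eqref{Cacc} and radial cut-off functions yields
\[
\sup_{B_{sr}}u^q\leq\frac{C}{(t-s)^{\nu}V(r)}\int_{B_{tr}}u^q\qquad\big(\tfrac12\leq s<t\leq1\big),
\]
with $C$ independent of $q$. Every positive exponent $q$ has such an exponent in $[q/\kappa,q]$. So by H\"older's inequality, all positive multiples of $u$ and $1/u$ satisfy \eqref{BG1} with $N=\kappa\nu$.

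Let $c=\fint_{B_r}\log u$. By \eqref{Cacc} with $q=0$, by \eqref{P} and by the volume estimate, we have $\fint_{B_r}(\log u-c)^2\leq C$. Thus $e^{-c}u$ and $e^c/u$ satisfy \eqref{BG2}, and both are uniformly bounded on $B_{r/2}$. After renaming $r$ and $\Lambda$, this is the Harnack inequality.

If $u$ is a positive harmonic function on $M$, apply the inequality to $u-\inf_Mu+\epsilon$. Letting $r\to\infty$ and then $\epsilon\to0$ shows that $u$ is constant. If $u$ is any harmonic function on $M$, apply it to $u-\inf_{B_{\Lambda r}}u$ and to $\sup_{B_{\Lambda r}}u-u$. This gives
\[
\operatorname{osc}_{B_r}u\leq\frac{C-1}{C+1}\operatorname{osc}_{B_{\Lambda r}}u\qquad(r\geq1).
\]
By iteration, $u\in\HH_d$ is constant whenever $\Lambda^d<(C+1)/(C-1)$.
\end{proof}

\subsection{Estimate of the dimension}
To obtain the exponent $2k-1$, we derive a mean value inequality directly from Proposition \ref{prop: ABP}. For $0<\delta\leq1$ and $R\geq1$ put
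\[
\epsilon(\delta)=\frac{\delta^2}{\log(e/\delta)},\qquad N_R(\delta)=\epsilon(\delta)^{-k}+R^{k-m}\epsilon(\delta)^{-m}.
\]
Then $N_R(\delta)\geq1$ and $N_R(\delta/2)\leq8^mN_R(\delta)$.

\begin{lem}\label{lem: mean value}
Let $u$ be harmonic on $M$. For $R\geq1$, $1\leq t\leq2$ and $0<\delta\leq1$,
\[
\sup_{\{f\leq(t-\delta)R\}}u^2\leq CN_R(\delta)R^{-k}\int_{\{f<tR\}}u^2 .
\]
\end{lem}

\begin{proof}
Let $\tau=1/R$ and pull $u$ back by $\Phi_\tau$, so that it becomes harmonic for $\w_\tau$. Put
\[
M(s)=\sup_{\{F_\tau\leq s\}}|u|,\qquad I=\int_{\{F_\tau<t\}}u^2d\mu_\tau .
\]
We must show that $M(t-\delta)^2\leq CN_R(\delta)I$, and we may assume $I>0$. It suffices to prove that
\begin{equation}\label{step}
M(s)\leq4^{-m}M(s+\delta)+C\sqrt{N_R(\delta)I}\qquad(0\leq s<s+\delta\leq t,\ \delta\leq1).
\end{equation}
Indeed, we can then iterate \eqref{step} from $s=t-\delta$ with the steps $\delta/2,\delta/4,\dots$, and the resulting series converges because $\sqrt8<4$.

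By \eqref{Ftau} there is a smooth function $\chi$ of $F_\tau$ with values in $[0,1]$ and $|\Delta\chi|\leq C\delta^{-2}$, which equals $0$ for $F_\tau\leq s$ and $1$ for $F_\tau\geq s+\delta/2$. Let $y_0$ be the constant of Proposition \ref{prop: ABP} for $D_3$. Let $c_1\leq y_0$ be a small positive constant, and put $y=c_1/N_R(\delta)$. On $\{F_\tau<s+\delta\}$ define
\[
w=\big(u-\sqrt{I/y}-M(s+\delta)\chi\big)_+ ,
\]
and extend it by zero. Then $w$ is continuous with compact support in $D_3$. By Chebyshev's inequality $\mu_\tau(\{w>0\})\leq y$, and on $\{w>0\}$ we have $\Delta w\geq-C\delta^{-2}M(s+\delta)$. The definition of $N_R$ gives
\[
\Theta_\tau(y)\leq2c_1^{1/m}\epsilon(\delta),\qquad\log(1/y)\leq C\log(e/c_1)\log(e/\delta).
\]
Hence Proposition \ref{prop: ABP} yields
\[
\sup w\leq Cc_1^{1/m}\log(e/c_1)\,M(s+\delta).
\]
Fix $c_1$ so small that the coefficient is at most $4^{-m}$. This estimate and the same one for $-u$ give \eqref{step}.
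\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: dimension}]
Let $\mathcal K\subset\HH_d$ be a subspace of finite dimension $n\geq1$. For large $R$, the form
\[
Q_R(u,v)=\int_{\{f<R\}}uv
\]
is positive definite on $\mathcal K$. By the growth assumption and the volume estimate, its determinant in a fixed basis is $O(R^{n(d+k)})$. Let $\beta=1+1/d$. It follows that there are arbitrarily large $R$ with
\[
\det Q_{\beta R}\leq\beta^{n(d+k+1)}\det Q_R .
\]
Fix such an $R$, and a basis $u_1,\dots,u_n$ which is orthonormal for $Q_{\beta R}$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{trace}
\int_{\{f<R\}}\sum_iu_i^2\geq n\beta^{-(d+k+1)}\geq\frac n{2^{k+1}e}.
\end{equation}

For any point $x$, the sum $\sum_iu_i^2(x)$ is the maximum of $u^2(x)$ over $u\in\mathcal K$ with $Q_{\beta R}(u,u)=1$. If $f(x)<R$, apply Lemma \ref{lem: mean value} with $t=\beta$ and $\delta=\frac12(\beta-f(x)/R)$, which lies in $[\frac1{2d},1]$. When $R$ is large enough in terms of $d$, we have $N_R(\delta)\leq2\epsilon(\delta)^{-k}$ on this interval. Therefore
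\begin{equation}\label{Bergman}
\sum_iu_i^2(x)\leq CR^{-k}(1+\log d)^k\big(\beta-f(x)/R\big)^{-2k}.
\end{equation}

It remains to integrate. For $s$ large, \eqref{identities} and $0\leq S\leq2A$ give $|\n f|^2\geq s$ on $\{f=s\}$, so
\[
\frac d{ds}\Vol\{f<s\}=\int_{\{f=s\}}\frac1{|\n f|}\leq\frac1s\int_{\{f=s\}}|\n f|=\frac1s\int_{\{f<s\}}\Delta f\leq Cs^{k-1}.
\]
We use this on $\{R/2\leq f<R\}$, and the bound $\Vol\{f<R/2\}\leq CR^k$ on the rest. Then \eqref{trace} and \eqref{Bergman} give
\[
n\leq C(1+\log d)^k\Big(1+\int_{1/2}^1(\beta-s)^{-2k}ds\Big)\leq C\,d^{2k-1}(1+\log d)^k .
\]
Since $\mathcal K$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
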